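# Stable rank via zero-cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the stable rank of every affine algebra over the algebraic closure of a finite field. It depends only on the dimension $d$: it is $1,2,2,3$ for $d=0,1,2,3$, and $d-1$ for $d\ge 4$, one less than the bound of Vaserstein and Suslin. The main step is to show that elementary matrices act transitively on unimodular rows of length $n$ in dimension $n\ge 3$, with no hypothesis on the characteristic or the singularities.

## 1. Introduction

The stable rank $\operatorname{sr}A$ of a commutative ring is the least $n\ge1$ such that every unimodular row $(a_1,\dots,a_n,b)$ can be shortened to a unimodular row $(a_1+\lambda_1b,\dots,a_n+\lambda_nb)$. By Bass [Ba], it is at most $d+1$ for a noetherian ring of dimension $d$. The problem of finding its exact value for polynomial rings and affine algebras goes back to Vaserstein and Suslin. The ring $F[x_1,\dots,x_d]$ has stable rank $d+1$ if $F=\mathbb R$ [Va2], and more generally if the Milnor group $K^M_d(F)$ is non-zero [Su1]. Over $k=\overline{\mathbb F}_p$ these groups vanish for $d\ge 2$, and Vaserstein and Suslin [VS, §17] proved that
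$$\operatorname{sr}A\le\max(2,\dim A)\tag{1}$$
for every affine $k$-algebra $A$. As far as we know, this bound has not been improved, and the exact value has remained open even for polynomial rings.

We show that for every affine $k$-algebra $A$ of dimension $d$,
$$\operatorname{sr}A=\begin{cases}1& d=0,\\ 2& d=1,2,\\ 3& d=3,\\ d-1& d\ge4.\end{cases}\tag{2}$$
The new upper bound comes from a statement about the set $\mathrm{Um}_n$ of unimodular rows and the elementary group $E_n$. If $B$ is an affine $k$-algebra, $n\ge3$ and $\dim B\le n$, then
$$\mathrm{Um}_n(B)=e_1E_n(B).\tag{3}$$
The bound (1) gives this for $\dim B<n$. For $\dim B=n$ and $p\ge n$, such rows were known to be completable to invertible matrices in two cases: by Fasel, Rao and Swan [FRS] if $B$ is smooth, and by Sharma [Sh] if $n\ge4$. Those results rest on the divisibility of a group of orbits, whereas (3) says that the group is zero.

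The proof of (3) reduces to $n=3$. As in [FRS, Sh], we use Bertini's theorem to move away from the singular locus, so that the first entry of the row defines a smooth surface $S\subset\operatorname{Spec}B$. The orbit of the row is then controlled by the higher Chow group $CH_0(S,1)$. This group is divisible, by the duality theorem of Suslin [Su2] and Geisser [Ge]. We show that it is torsion by averaging over hyperplane sections defined over a large finite field, an argument related to Garland's method [Gar] and to index calculus on plane curves [Di]. Next we prove that it maps to zero in $K_1(B)$, and the Vaserstein symbol converts this into (3). The lower bounds in (2) come from explicit rows. They use hypersurfaces of index greater than one over $k(t)$, an idea due to Mohan Kumar [MK].

From now on $k=\overline{\mathbb F}_p$, and an affine algebra is a non-zero commutative $k$-algebra of finite type. We use the following standard facts [Ba, Va1, Va2]. The stable rank does not increase on passing to a quotient, and rows of length $n+1$ can be shortened for all $n\ge\operatorname{sr}A$. The map $GL_n(A)\to K_1(A)$ is surjective for $n\ge \operatorname{sr}A$. For $n>\operatorname{sr}A$ its kernel is $E_n(A)$, and $E_n(A)$ is transitive on $\mathrm{Um}_n(A)$.

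## 2. Hyperplane sections

Let $X$ be a smooth connected projective surface over $k$, let $H$ be a very ample line bundle, and let $L=H^{\otimes n}$ with $n\ge7$. Then $H^0(X,L)\to H^0(Z,L)$ is surjective for every subscheme $Z$ of length at most $8$. Put $r=L^2$ and $N=\dim|L|$. Smooth members of $|L|$ are connected, hence irreducible.

Fix a model of $(X,L)$ over a finite field, and let $\mathbb F_q$ run through its finite extensions. All error terms refer to $q\to\infty$ and are uniform in the points and curves involved. For $T\subset X(\mathbb F_q)$, let $\mathcal H_T$ be the set of smooth members of $|L|$ over $\mathbb F_q$ which contain $T$, and put $\mathcal H=\mathcal H_\emptyset$. For $a,b\in\mathcal H$ we write $a\sim b$ if $a\cap b$ consists of $r$ distinct $\mathbb F_q$-points.

The first lemma is a variant of the uniform position principle, cf. [BH, En].

**Lemma 2.1.** *Let $|T|\le4$ and $0\le s\le2$, and let $b_1,\dots,b_s\in\mathcal H$ be distinct. Put $r_i=r-|T\cap b_i|$. Then*
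$$\#\{a\in\mathcal H_T:\ a\sim b_i\text{ for all }i\}=(1+o(1))\,\frac{q^{N-|T|}}{r_1!\cdots r_s!}.$$

*Proof.* Let $P\cong\mathbb P^{N-|T|}$ be the system of members through $T$. A member of $P$ determines, up to a scalar, a section of $L|_{b_i}(-T\cap b_i)$, whose zeros we call residual. For an effective divisor $D$ of degree at most $4$ on $b_i$, residual vanishing on $D$ imposes $\deg D$ independent conditions. Being singular at a given point imposes three conditions, or two if the point lies in $T$. Hence the smooth members transversal to all $b_i$ form a dense open set $P^\circ\subset P$. Let $W\to P^\circ$ be the finite étale cover which orders the residual zeros on each $b_i$. We claim that its geometric monodromy group is $\prod_i S_{r_i}$.

Consider the triples $(y,y',a)$, where $y\ne y'$ are residual zeros of $a$ on $b_i$. They form a projective bundle over the complement of the diagonal in $b_i\times b_i$. Thus the monodromy is $2$-transitive on the $i$th factor.

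The pairs $(y,a)$ with $y$ a multiple residual zero on $b_i$ form an irreducible variety of dimension $\dim P-1$. For a general such pair, $y$ is a double zero, the other residual zeros on $b_i$ are simple, and so are those on $b_j$ for $j\ne i$. This follows by counting conditions for $3y$ and for $2y+2y'$, with $y\notin T\cup b_j$ and $y'$ on $b_i$ or $b_j$.

The scheme of residual zeros on $b_i$ is a projective bundle over $b_i$, so it is smooth. Over the strict henselization of $P$ at such an $a$, it therefore splits into $r_i-2$ sections and one integral scheme of degree $2$. The corresponding scheme for $b_j$ splits completely. As these covers are generically étale, the monodromy contains an element which is a transposition in the $i$th factor and trivial in the other. By $2$-transitivity it contains all such elements, which proves the claim.

So $W$ is geometrically irreducible. It varies in a family of finite type with $(T,b_1,\dots,b_s)$, so the Lang–Weil estimate gives $\#W(\mathbb F_q)=(1+o(1))q^{N-|T|}$ uniformly. The fibers of $W(\mathbb F_q)$ over the set to be counted have $\prod r_i!$ elements. $\square$

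**Proposition 2.2.** *The following holds for all sufficiently large $q$. Let $\psi(x,a)$ be a real function of $a\in\mathcal H$ and $x\in a(\mathbb F_q)$ such that*
$$\sum_{y\in a\cap b}\psi(y,a)=\sum_{y\in a\cap b}\psi(y,b)\qquad\text{whenever }a\sim b.\tag{4}$$
*Then $\psi(x,a)$ is independent of $a$.*

*Proof.* Suppose not. Functions of $x$ satisfy (4). After subtracting one and scaling, we can assume that $\max|\psi|=1$ and that every function of $x$ has distance at least $1$ from $\psi$ in the maximum norm. All functions below are then bounded in terms of $r$.

For a function $h$ on $a(\mathbb F_q)$, let $\bar h(a)$ be its mean. Define
$$[h,b]=(r-1)!\sum_{y\in a\cap b}h(y)\quad\text{if }a\sim b,\qquad [h,b]=0\quad\text{otherwise}.$$
We write $\mathbb E$ for the average over a finite set. Let $T=\{x,z\}$, where $z=x$ is allowed, and suppose $a\cap T=\{x\}$. Since $\#a(\mathbb F_q)=(1+o(1))q$, Lemma 2.1 applied to the sets $T\cup\{y\}$ gives
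$$\mathbb E_{b\in\mathcal H_T}[h,b]=h(x)+(r-1)\bar h(a)+o(1).\tag{5}$$
If $h'$ is a function on a second curve $a'\ne a$ with $a'\cap T=\{x\}$, the lemma applied to the sets $T\cup\{y,y'\}$ gives
$$\mathbb E_{b\in\mathcal H_T}\big([h,b][h',b]\big)=\mathbb E_{b\in\mathcal H_T}[h,b]\cdot\mathbb E_{b\in\mathcal H_T}[h',b]+o(1).\tag{6}$$
Indeed, the main terms factor unless $y$ or $y'$ lies in $(a\cap a')\setminus\{x\}$, and the proportion of $b$ meeting this set is $O(1/q)$.

Write $\psi_a=\psi(\cdot,a)$, and put
$$\chi(x,a)=\psi(x,a)+(r-1)\bar\psi_a(a),\qquad\theta(x)=\mathbb E_{a\in\mathcal H_x}\chi(x,a).$$
By (4) we have $[\psi_a,b]=[\psi_b,a]$, so (5) gives
$$\chi(x,a)=\mathbb E_{b\in\mathcal H_x}[\psi_b,a]+o(1).\tag{7}$$
Outside a proportion $o(1)$ of the pairs $(b,b')\in\mathcal H_x^2$, the two curves are distinct and meet $T$ only in $x$. Hence (5), (6) and (7) show that the averages of $\chi(x,a)$ and $\chi(x,a)^2$ over $a\in\mathcal H_T$ are $\theta(x)+o(1)$ and $\theta(x)^2+o(1)$. Setting $\epsilon=\chi-\theta$ and renaming the points, we obtain
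$$\mathbb E_{b\in\mathcal H_{\{x,y\}}}|\epsilon(y,b)|=o(1)\qquad\text{for all }x,y\in X(\mathbb F_q).\tag{8}$$

We substitute this back into (7). Let $\bar\chi(b)$ be the mean of $\chi(\cdot,b)$. Then $\psi(y,b)=\chi(y,b)-\frac{r-1}{r}\bar\chi(b)$, so for $a\sim b$,
$$\sum_{y\in a\cap b}\psi(y,b)=\sum_{y\in a\cap b}\chi(y,b)-(r-1)\bar\chi(b).\tag{9}$$
A member of $\mathcal H_x$ passes through a given point $y\ne x$ with probability $(1+o(1))/q$. There are $(1+o(1))q$ rational points on $a$ and $(1+o(1))q^2$ on $X$. So (8) implies
$$\mathbb E_{b\in\mathcal H_x}\sum_{y\in(a\cap b)(\mathbb F_q)}|\epsilon(y,b)|=o(1),\qquad \mathbb E_{b\in\mathcal H_x}\frac1q\sum_{y\in b(\mathbb F_q)}|\epsilon(y,b)|=o(1).$$
When we insert (9) in (7), we may therefore replace $\chi$ by $\theta$.

Let $\Theta$ be the mean of $\theta$ on $X(\mathbb F_q)$. A member of $\mathcal H_x$ passes through two further given points with probability $(1+o(1))/q^2$. Computing first and second moments gives $\mathbb E_{b\in\mathcal H_x}|\bar\theta(b)-\Theta|=o(1)$. Now (7), (9) and (5) yield, for every $(x,a)$,
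$$\chi(x,a)=\theta(x)+(r-1)\bar\theta(a)-(r-1)\Theta+o(1).$$
Consequently $\bar\chi(a)=r\bar\theta(a)-(r-1)\Theta+o(1)$, and
$$\psi(x,a)=\theta(x)-\tfrac{r-1}{r}\Theta+o(1).$$
For large $q$ this contradicts the normalization of $\psi$. $\square$

## 3. Zero-cycles on affine surfaces

For a smooth surface $X$, the group $CH_0(X,1)=CH^2(X,1)=H^1(X,\mathcal K_2)$ is the homology of the Gersten complex
$$K_2(k(X))\xrightarrow{\ \partial\ }\bigoplus_{C}k(C)^\times\xrightarrow{\ \operatorname{div}\ }Z_0(X).$$
We write $(C,u)$ for the element $u$ of the summand $k(C)^\times$.

In this section $S$ is a smooth affine scheme of pure dimension two. In the proofs we can assume that it is connected. Recall that the complement of a non-empty affine open subset of an integral projective surface is connected.

**Lemma 3.1.** *a) The group $CH_0(S,1)$ is divisible, and $CH_0(S)=0$.*

*b) For every strictly $\mathbb A^1$-invariant Nisnevich sheaf $M$ we have $H^2(S,M)=0$.*

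*Proof.* a) For every $m\ge1$, the group $CH_0(S,1;\mathbb Z/m)$ is dual to $H^1_c(S_{\rm et},\mathbb Z/m)$. This is due to Suslin [Su2] for $m$ prime to $p$, and to Geisser [Ge, §5] in general.

Let $X$ be a smooth projective compactification of $S$ with boundary $D$. Then $D$ is connected, and so is its preimage in every connected finite étale cover of $X$. Hence $H^0(X,\mathbb Z/m)\to H^0(D,\mathbb Z/m)$ is surjective and $H^1(X,\mathbb Z/m)\to H^1(D,\mathbb Z/m)$ is injective, so $H^1_c(S,\mathbb Z/m)=0$. By the coefficient sequence, $CH_0(S,1)$ is divisible and $CH_0(S)$ is torsion free. The latter group is also torsion, because smooth affine curves over $k$ have torsion Picard groups.

b) The group $H^2(S,M)$ is generated by the images of the groups $H^2_x(S,M)$ for closed points $x$ [Mo, Ch. 5]. Serre's construction gives an exact sequence $0\to\mathcal O\to P\to\mathfrak m_x\to0$ with $P$ projective of rank two. By a), $P$ is stably free, and by (1) it is free. Two generators of $\mathfrak m_x$ define a map $h:S\to\mathbb A^2$ which is étale at $x$ and satisfies $h^{-1}(0)=\{x\}$. By excision, $h^*:H^2_0(\mathbb A^2,M)\to H^2_x(S,M)$ is bijective. Thus the image of $H^2_x(S,M)$ lies in $h^*H^2(\mathbb A^2,M)=0$. $\square$

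The next statement is predicted by Parshin's conjecture; see [Gr] for classes of surfaces where that conjecture is known. We need it for arbitrary $S$ and prove it directly.

**Proposition 3.2.** *The group $CH_0(S,1)$ is torsion.*

*Proof.* Let $z=\sum(C_i,u_i)$ be a cycle. We are free to replace it by a multiple.

*Step 1: passing to a projective surface.* Let $\bar S$ be a smooth projective compactification. Choose a sequence of blow-ups $\pi:X\to\bar S$ such that the strict transforms of the $C_i$ and the components of $D=X\setminus\pi^{-1}(S)$ are smooth. On $X$, the cycle $\sum\operatorname{div}u_i$ is supported on $D$ and on finitely many fibers over $S$. Each of these sets is connected, and the cycle has degree zero on each.

Zero-cycles of degree zero on a connected projective curve over $k$ are torsion modulo rational equivalence. So we can add functions on boundary and exceptional curves to extend a multiple of $z$ to a cycle on $X$ supported on smooth curves. Restriction and push-forward recover this multiple of $z$, so it suffices to treat the cycle on $X$.

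*Step 2: moving to hyperplane sections.* Let $C\subset X$ be smooth and $u\in k(C)^\times$. Choose $f\in k(X)^\times$ with $\operatorname{div}f=C+E$, where the reduced support $|E|$ does not contain $C$ and avoids the zeros and poles of $u$. The unit group of the finite scheme $C\cap|E|$ is torsion, so after passing to a power we have $u=1$ on this scheme. Then $u$ on $C$ and $1$ on $|E|$ glue to a rational function $g$ on $\Gamma=C\cup|E|$ which is a unit at all singular points.

Fix a very ample $H$. For every large $n$ we can write $g=s/s'$, where $s,s'$ are sections of $L=H^{\otimes n}$ on $\Gamma$ with finitely many zeros, all at smooth points. For large $n$ these sections lift to $X$, and $L(-\Gamma)$ is very ample. Among the lifts, being singular at a given point off $\Gamma$ imposes three conditions, and being singular at one of the zeros on $\Gamma$ imposes at least one. So general lifts $\tilde s,\tilde s'$ have smooth zero schemes. The element $\partial\{f,\tilde s/\tilde s'\}$ is the sum of $(C,u^{\pm1})$ and terms on these two curves. Hence we can assume that $z$ is supported on smooth members of one system $|L|$ as in §2.

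*Step 3: averaging.* It suffices to show that $\phi(z)=0$ for every homomorphism $\phi:\operatorname{coker}\partial\to\mathbb R$. For a smooth member $a\in|L|$, the map $u\mapsto\phi(a,u)$ kills the torsion group $k^\times$. It therefore extends from principal divisors to all divisors, which gives numbers $\psi(x,a)$ with
$$\phi(a,u)=\sum_{x\in a(k)}\operatorname{ord}_x(u)\,\psi(x,a).$$
For distinct smooth members put
$$\langle a,b\rangle=\sum_x(a\cdot b)_x\big(\psi(x,a)-\psi(x,b)\big),$$
and put $\langle a,a\rangle=0$. Let $s_a$ be an equation of $a$. For distinct $a,b,c$, the tame symbols of $\{s_a/s_c,s_b/s_c\}$ on these curves are, up to sign, $s_b/s_c$, $s_c/s_a$ and $s_a/s_b$. Hence
$$\langle a,b\rangle+\langle b,c\rangle+\langle c,a\rangle=0.$$
Fix $c$, and subtract the constant $\langle a,c\rangle/r$ from $\psi(\cdot,a)$. This does not affect principal divisors, and afterwards $\langle a,b\rangle=0$ for all $a,b$. In particular (4) holds over every $\mathbb F_q$. By Proposition 2.2, $\psi(x,a)=\theta(x)$ for a function $\theta$ on $X(k)$. Thus $\phi(z)=\theta(\operatorname{div}z)=0$. $\square$

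Let $\Pi(S)$ be the quotient of $SL_2(\mathcal O(S))$ by the normal subgroup of matrices $\sigma(1)$, where $\sigma\in SL_2(\mathcal O(S)[t])$ and $\sigma(0)=1$.

**Corollary 3.3.** *Both $SK_1(S)$ and $\Pi(S)$ are divisible abelian torsion groups.*

*Proof.* We show that both are isomorphic to $H^1(S,\mathcal K_2)$. For $SK_1(S)$ this follows from the Brown–Gersten–Quillen spectral sequence, since $H^2(S,\mathcal K_3)$ is a quotient of $CH_0(S)\otimes k^\times=0$.

By [AHW, Thm. 2.4.2 and §3.3], $\Pi(S)$ is the group $[S,SL_2]$ of maps in the $\mathbb A^1$-homotopy category. The space $SL_2$ is $\mathbb A^1$-connected, its homotopy sheaves are strictly $\mathbb A^1$-invariant, and $\pi_1^{\mathbb A^1}SL_2=\mathcal K_2^{MW}$ [Mo, Ch. 6]. Since $\dim S=2$, its Postnikov tower gives an exact sequence of groups
$$H^2(S,\pi_2^{\mathbb A^1}SL_2)\to[S,SL_2]\to H^1(S,\mathcal K_2^{MW})\to0.$$
The first term vanishes by Lemma 3.1 b). The kernel of the surjection $\mathcal K_2^{MW}\to\mathcal K_2$ is the unramified sheaf $I^3$, the third power of the fundamental ideal in the Witt ring of symmetric bilinear forms ([Mo], and [Ca] in characteristic two). It vanishes on the small Nisnevich site of $S$, because $I^3(F)=0$ for fields of transcendence degree two over $k$. $\square$

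## 4. The Gysin map

Let $Y$ be a reduced affine scheme of finite type over $k$, of dimension three. Let $Z\subset Y$ be the complement of the open set where $Y$ is smooth of dimension three. Suppose that the zero scheme $i:S\to Y$ of a function $a$ is a smooth surface disjoint from $Z$. Then $a$ is a non-zero-divisor, so there is a push-forward $i_*:K(S)\to K(Y)$.

**Theorem 4.1.** *The map $i_*:SK_1(S)\to K_1(Y)$ is zero.*

The $p$-primary part requires two lemmas. We write $\nu^j_r=W_r\Omega^j_{\log}$.

**Lemma 4.2.** *If $U$ is a smooth quasi-projective $k$-scheme of pure dimension $d$, then $H^1(U_{\rm Zar},\nu_r^d)\to H^1(U_{\rm Zar},W_r\Omega^d)$ is injective.*

*Proof.* We use the following properties of the de Rham–Witt complex [Il, I.3], [CSS, §1]. In top degree, $F:W_{r+1}\Omega^d\to W_r\Omega^d$ is surjective, and its kernel is killed by the restriction $R$. So $CF=R$ defines an operator $C$ on $W_r\Omega^d$. There is an exact sequence of étale sheaves
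$$0\to\nu_r^d\to W_r\Omega^d\xrightarrow{1-C}W_r\Omega^d\to0.$$
For $j<r$, the quotient $p^jW_r\Omega^d/p^{j+1}W_r\Omega^d$ is semilinearly isomorphic to $\Omega^d$, and $C$ induces the Cartier operator on it.

Since Zariski $H^1$ injects into étale $H^1$, it suffices to show that $1-C$ is surjective on $H^0(U,W_r\Omega^d)$. Filter this group by the $H^0(U,p^jW_r\Omega^d)$. The graded pieces are $C$-stable $k$-subspaces of $H^0(U,\Omega^d)$. The Cartier operator does not increase pole orders on a normal compactification of $U$, so each piece is a union of finite-dimensional $C$-stable subspaces. On each of these $1-C$ is surjective, because $C$ is $p^{-1}$-linear and $k$ is algebraically closed. $\square$

Let $KH$ be homotopy $K$-theory. It is nil-invariant, agrees with $K$ on regular schemes, and satisfies cdh descent [Ci].

**Lemma 4.3.** *Let $T$ be quasi-projective over $k$, of dimension at most three.*

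*a) We have $KH_j(T;\mathbb Z/p^r)=0$ for $j>\dim T$.*

*b) Each homotopy group of the fiber $\mathcal F(T)$ of $K(T)\to KH(T)$ has finite exponent.*

*Proof.* We use induction on $\dim T$. By Geisser–Hesselholt [GH, Thm. A], each relative $K$-group of a nilpotent ideal in an $\mathbb F_p$-algebra has finite exponent. Using a finite affine cover, we can therefore assume that $T$ is reduced. By Cossart–Piltant [CP], there is a projective resolution $\tilde T\to T$ which is an isomorphism outside the singular locus $D$. Let $\tilde D$ be the preimage of $D$.

Part a) holds for smooth schemes by Geisser–Levine [GL, §8]. The general case follows from the exact sequence, with coefficients $\mathbb Z/p^r$,
$$KH_{j+1}(\tilde D)\to KH_j(T)\to K_j(\tilde T)\oplus KH_j(D).$$

For b), let $D_n$ and $\tilde D_n$ be the infinitesimal thickenings. We have $\mathcal F(\tilde T)=0$. By pro-cdh descent for $K$-theory [KST, Thm. A] and cdh descent for $KH$, the map
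$$\pi_j\mathcal F(T)\to\big\{\pi_j\operatorname{fib}\big(\mathcal F(D_n)\to\mathcal F(\tilde D_n)\big)\big\}_n$$
is an isomorphism of pro-groups. Its source is constant, so it is injective for some $n$. Each term on the right has finite exponent by induction. $\square$

*Proof of Theorem 4.1.* By Corollary 3.3, it suffices to consider $\gamma\in SK_1(S)$ of prime power order $m$. Lift it to $\tilde\gamma\in K_2(S;\mathbb Z/m)$.

*The case $m=\ell^r$ with $\ell\ne p$.* The residue fields of $Y$ have cohomological dimension at most three. By the Quillen–Lichtenbaum theorem in the form [CM, Thm. 1.2], the map $K_1(Y)\to K_1^{\rm et}(Y)$ is an isomorphism after localizing at $\ell$. So it suffices to show that $i_*\tilde\gamma$ vanishes in $K_2^{\rm et}(Y;\mathbb Z/m)$.

Push-forward defines a map of presheaves of spectra $i_*K_S/m\to K_Y/m$ on $Y_{\rm et}$, and hence a map of descent spectral sequences $H^s(Y_{\rm et},\pi_t)\Rightarrow\pi_{t-s}$. By Gabber–Suslin rigidity [Gab], the homotopy sheaves in positive degree are $i_*\mu_m^{\otimes j}$ and $\mu_m^{\otimes j}$ in degree $2j$, and zero in odd degrees. The map between them is zero. Indeed, $i^*$ is surjective on stalks by rigidity, and $i_*i^*=0$ because $S$ is principal.

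The component of $\tilde\gamma$ in $H^0(Y,i_*\mu_m)$ is $\det\gamma=1$, so $\tilde\gamma$ has filtration at least two. It follows that $i_*\tilde\gamma$ has filtration at least three. But $H^s(Y_{\rm et},\pi_{s+2})$ vanishes for $s=3$ by parity, and for $s>3$ because $Y$ is affine. Thus $i_*\tilde\gamma$ vanishes in étale $K$-theory.

*The case $m=p^r$.* Let $\pi:\tilde Y\to Y$ be a resolution of the union of the three-dimensional components, which is an isomorphism over $Y\setminus Z$. We regard $S$ as a subscheme of $\tilde Y$, and let $\xi\in K_2(\tilde Y;\mathbb Z/m)$ be the push-forward of $\tilde\gamma$.

On a smooth scheme the Zariski sheaf $\mathcal K_j(\mathbb Z/p^r)$ is $\nu_r^j$, and it injects into its generic stalks [GL, §8]. Since $\nu_r^j=0$ on $\tilde Y$ for $j>3$, Zariski descent gives exact sequences
$$0\to H^1(U,\nu_r^3)\to K_2(U;\mathbb Z/m)\to H^0(U,\nu_r^2),$$
natural in the open set $U\subset\tilde Y$. The class $\xi$ vanishes on the dense open set $\tilde Y\setminus S$. So it lies in $H^1(\tilde Y,\nu_r^3)$ and restricts to zero in $H^1(\tilde Y\setminus S,\nu_r^3)$.

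The sheaf $W_r\Omega^3$ is quasi-coherent on $W_r\tilde Y$, and $Y$ is affine, so
$$H^1(\tilde Y,W_r\Omega^3)=H^0(Y,R^1\pi_*W_r\Omega^3).$$
The image of $\xi$ in this group vanishes on $Y\setminus S$, and the sheaf $R^1\pi_*W_r\Omega^3$ vanishes on $Y\setminus Z$. These two open sets cover $Y$. Hence the image is zero, and $\xi=0$ by Lemma 4.2.

As $\dim\pi^{-1}(Z)\le2$, Lemma 4.3 a) and cdh descent show that
$$KH_2(Y;\mathbb Z/m)\to K_2(\tilde Y;\mathbb Z/m)\oplus KH_2(Z;\mathbb Z/m)$$
is injective. It sends $i_*\tilde\gamma$ to $(\xi,0)=0$, so $i_*\gamma$ vanishes in $KH_1(Y)$. Thus $i_*$ maps the $p$-primary part of $SK_1(S)$, which is divisible, into the kernel of $K_1(Y)\to KH_1(Y)$. This kernel has finite exponent by Lemma 4.3 b), so the map is zero. $\square$

## 5. The main theorem

### 5.1 Unimodular rows

We recall the Vaserstein symbol [VS, §§3, 5]. The abelian group $W_E(B)$ consists of the alternating matrices of Pfaffian one, up to stabilization and the relation $[M]=[\varepsilon^tM\varepsilon]$ for elementary $\varepsilon$. For a $4\times4$ matrix, $-[M]=[M^{-1}]$. For rows $v,w\in B^3$ with $vw^t=1$, put
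$$M(v,w)=\begin{pmatrix}0&v_1&v_2&v_3\\-v_1&0&w_3&-w_2\\-v_2&-w_3&0&w_1\\-v_3&w_2&-w_1&0\end{pmatrix}.$$
Its class $V(v)\in W_E(B)$ depends only on the orbit $vE_3(B)$. We need two properties.

a) For $a\in B$, the map $\rho_a:SL_2(B/a)\to W_E(B)$, $\sigma\mapsto V(a,e_1\sigma)$, is a homomorphism. This is Vaserstein's rule [VS, Thm. 5.2].

b) If $\operatorname{sr}B\le3$, then $V$ is injective on $\mathrm{Um}_3(B)/E_3(B)$. Indeed, injectivity holds whenever $E_n(B)$ is transitive on $\mathrm{Um}_n(B)$ and equals $SL_n(B)\cap E(B)$ for all $n\ge4$. See [VS, Thm. 5.2], the proof of [RK, Cor. 3.5], or [Sy, §4].

**Theorem 5.1.** *Let $n\ge3$, and let $B$ be an affine algebra of dimension at most $n$. Then $\mathrm{Um}_n(B)=e_1E_n(B)$.*

*Proof.* Elementary matrices lift along surjections, so we can assume that $B$ is reduced. Suppose $n>3$. By prime avoidance, we can add a combination of the other entries to $a_n$ so that $\dim B/a_n\le n-1$. By induction we can then arrange $(a_1,\dots,a_{n-1})\equiv e_1\pmod{a_n}$, and such a row is equivalent to $e_1$. So let $n=3$. By (1) we can assume that $\dim B=3$.

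Let $Y=\operatorname{Spec}B$, let $Z$ be as in §4, and let $v=(a,b,c)$. Since $\dim Z\le2$, the bound (1) allows us to arrange $v|_Z=e_1$. Replace $a$ by $a+\lambda b+\mu c$, where $\lambda,\mu$ are general polynomials of degree at most one in a set of generators of $B$. On the set $\{b=c=0\}$, which contains $Z$, this function has no zero. At every other closed point, the vanishing of its $1$-jet imposes four conditions on $(\lambda,\mu)$. Hence $S=\operatorname{Spec}B/a$ is either empty, in which case we are done, or a smooth surface disjoint from $Z$.

*Claim 1: $\rho_a$ factors through $\Pi(S)$.* Let $\sigma(t)\in SL_2(\mathcal O(S)[t])$, and lift its first row to obtain $v(t)=(a,e_1\sigma(t))\in\mathrm{Um}_3(B[t])$. Let $R$ be the localization of $B$ at a maximal ideal. If $a$ is a unit in $R$, then $v(t)\in e_1E_3(R[t])$. Otherwise $R$ is regular. Then $v(t)\in e_1SL_3(R[t])$ by Lindel [Li], and $SL_3(R[t])=E_3(R[t])$ by Vorst [Vo]. So $v(t)$ is elementarily equivalent to $v(0)$ locally on $Y$. By the local–global principle [Ra], the same holds over $B[t]$. Setting $t=1$ proves the claim.

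*Claim 2: $2\rho_a=0$.* Let $v'$ be a unimodular row with first entry $a$, and choose $w$ with $v'w^t=1$. The pair $(v',w)$ is a map from $Y$ to the smooth quadric $Q=\{xy^t=1\}\subset\mathbb A^6$. The divisor $j:Q'=\{x_1=0\}\to Q$ is isomorphic to $SL_2\times\mathbb A^1$. Its complement is $\mathbb G_m\times\mathbb A^4$, which has trivial $SK_1$.

By localization, the class of $M(x,y)$ in $SK_1(Q)$ is $j_*\beta$ for some $\beta\in K_1(Q')=k^\times\oplus SK_1(Q')$. As $Q'$ is principal, $j_*$ kills $k^\times$, and we can take $\beta\in SK_1(Q')$. Since $a$ is a non-zero-divisor, push-forward commutes with base change to $Y$. Hence the class of $M=M(v',w)$ in $K_1(B)$ is $i_*(\beta|_S)$, which vanishes by Theorem 4.1.

So $M$ is an elementary matrix, and in $W_E(B)$ we get
$$-[M]=[M^{-1}]=[M^tM^{-1}M]=[-M]=[M].$$
The last equality uses the scalar matrix $\sqrt{-1}\in SL_4(k)=E_4(k)$. This proves Claim 2.

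Now $(b,c)$ is, modulo $a$, the first row of some $\sigma\in SL_2(\mathcal O(S))$. By Corollary 3.3, $\sigma=\tau^2$ in $\Pi(S)$ for some $\tau$. The two claims give $V(v)=2\rho_a(\tau)=0$, and the theorem follows from b). $\square$

### 5.2 Lower bounds

Let $\iota\in CH^n(\mathbb A^n\setminus0,1)$ be the class whose boundary in the localization sequence [Bl] is the origin.

**Lemma 5.2.** *Let $A$ be a domain which is finite of degree $N$ over $P=k[x_1,\dots,x_d]$. Let $(v_1,\dots,v_n,f)$ be a unimodular row over $P$, with $n\ge2$, such that $Y=\{f=0\}$ is smooth and connected. Regard $v$ as a map $Y\to\mathbb A^n\setminus0$. If $\operatorname{sr}A\le n$, then $Nv^*\iota=0$ in $CH^n(Y,1)$.*

*Proof.* Shortening the row over $A$ gives a map $\operatorname{Spec}A\to\mathbb A^n\setminus0$ which agrees with $v$ over $Y$. The push-forward of $[\operatorname{Spec}A]$ to $\mathbb A^d\times(\mathbb A^n\setminus0)$ is a finite correspondence $\Gamma$ of degree $N$. Its restriction to $Y$ is supported on the graph of $v$, so it equals $N$ times this graph.

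The functor $CH^n(-,1)=H^{2n-1}(-,\mathbb Z(n))$ is a homotopy invariant presheaf with transfers [MVW]. Hence $Nv^*\iota$ is the restriction of $\Gamma^*\iota\in CH^n(\mathbb A^d,1)=CH^n(k,1)=0$. $\square$

**Proposition 5.3.** *Let $A$ be an affine algebra of dimension $d$. Then $\operatorname{sr}A\ge2$ if $d\ge1$, $\operatorname{sr}A\ge3$ if $d=3$, and $\operatorname{sr}A\ge d-1$ if $d\ge4$.*

*Proof.* We can assume that $A$ is a domain. Let $d\ge1$, and let $x\ne y$ be closed points. If $\operatorname{sr}A=1$, then units lift from quotients of $A$, so $u\mapsto u(x)/u(y)$ maps $A^\times/k^\times$ onto $k^\times$. This is impossible, because $A^\times/k^\times$ is finitely generated.

For $d\ge3$, choose a Noether normalization, of degree $N$ say, and a prime $\ell>\max(N,d,p)$. We apply Lemma 5.2 to a row
$$(x_1,\dots,x_n,\ 1-zg),\qquad g\in(x_1,\dots,x_n),$$
where $z$ is the last variable and $g$ does not involve $z$. This row is unimodular, and $Y$ is the open set $\{g\ne0\}$ of $\mathbb A^{d-1}$.

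For $d=3$, take $n=2$. Let $g(x_1,x_2)$ be a Weierstrass equation of an elliptic curve $E$, translated so that the origin is a point of order $\ell$. The boundary of $v^*\iota$ in $CH_0(\{g=0\})\cong E(k)$ is this point, which is not killed by $N$. So $\operatorname{sr}A>2$.

For $d\ge4$, take $n=d-2$, call the variables $x_1,\dots,x_n,t,z$, and put
$$g=tx_1^\ell+t^2x_2^\ell+\dots+t^nx_n^\ell .$$
Let $K=k(t)$ and $G=\{g=0\}\subset\mathbb A^n_K$. The restriction of $v^*\iota$ to $\mathbb A^n_K\setminus G$ has boundary $[0]\in CH_0(G)$.

An extension of $K$ of degree prime to $\ell$ has a place above $t=0$ whose ramification index is prime to $\ell$. At this place, the non-zero terms of $g$ have valuations which are distinct modulo $\ell$. So $g$ has no non-trivial zero in such an extension. Thus all closed points at infinity in the projective closure of $G$ have degree divisible by $\ell$. The degree therefore defines a homomorphism $CH_0(G)\to\mathbb Z/\ell$ sending $[0]$ to $1$. Hence $Nv^*\iota\ne0$, and $\operatorname{sr}A>d-2$. $\square$

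*Remark.* The rows $(x_1,\dots,x_n)$ on these varieties $Y$ do not lie in $e_1E_n$, because they do not lift to unimodular rows on $\mathbb A^d$. So Theorem 5.1 fails for $n=\dim B=2$, and for $\dim B=n+1$ for every $n\ge2$, even if $B$ is smooth.

### 5.3 The stable rank

**Theorem 5.4.** *The stable rank of an affine algebra $A$ of dimension $d$ over $\overline{\mathbb F}_p$ is given by (2).*

*Proof.* If $d=0$, then $A$ is semilocal and $\operatorname{sr}A=1$. By (1) and Proposition 5.3, it remains to show that $\operatorname{sr}A\le n=d-1$ for $d\ge4$.

Let $(v,b)$ be a unimodular row with $v\in A^n$. Let $\mathfrak a$ be the intersection of the minimal primes not containing $b$. The ring $A/(\mathfrak a+bA)$ is zero or has dimension at most $n$. By Theorem 5.1, there are $\varepsilon\in E_n(A)$ and $\lambda\in A^n$ with
$$v+b\lambda\equiv e_1\varepsilon\pmod{\mathfrak a}.$$
So $v+b\lambda$ has no zero on $\operatorname{Spec}A/\mathfrak a$. On $\operatorname{Spec}A/b$ it agrees with $v$, which has no zero there. These two closed sets cover $\operatorname{Spec}A$, so $v+b\lambda$ is unimodular. $\square$

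## 6. Applications

**Corollary 6.1.** *Let $A$ be an affine algebra of dimension $d\ge3$ over $\overline{\mathbb F}_p$.*

*a) The map $GL_{d-1}(A)\to K_1(A)$ is surjective, and stably free $A$-modules of rank at least $d-1$ are free.*

*b) If $d\ge4$, then $GL_n(A)/E_n(A)\to K_1(A)$ is bijective for all $n\ge d$.*

*Proof.* Part a) follows because $E_n(A)$ is transitive on $\mathrm{Um}_n(A)$ for all $n\ge d$, by Theorem 5.1. Part b) follows from $\operatorname{sr}A=d-1$. $\square$

For smooth algebras whose characteristic is large with respect to $d$, part b) is due to Fasel, Rao and Swan [FRS, Cor. 7.8].

## References

[AHW] A. Asok, M. Hoyois, M. Wendt, Affine representability results in $\mathbb A^1$-homotopy theory II, Geom. Topol. 22 (2018).

[Ba] H. Bass, K-theory and stable algebra, Publ. Math. IHÉS 22 (1964).

[BH] E. Ballico, A. Hefez, On the Galois group associated to a generically étale morphism, Comm. Algebra 14 (1986).

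[Bl] S. Bloch, The moving lemma for higher Chow groups, J. Algebraic Geom. 3 (1994).

[Ca] R. Carlier, Milnor–Witt K-theory and Witt K-theory of a field, preprint (2023).

[Ci] D.-C. Cisinski, Descente par éclatements en K-théorie invariante par homotopie, Ann. of Math. 177 (2013).

[CM] D. Clausen, A. Mathew, Hyperdescent and étale K-theory, Invent. Math. 225 (2021).

[CP] V. Cossart, O. Piltant, Resolution of singularities of threefolds in positive characteristic I, II, J. Algebra 320 (2008), 321 (2009).

[CSS] J.-L. Colliot-Thélène, J.-J. Sansuc, C. Soulé, Torsion dans le groupe de Chow de codimension deux, Duke Math. J. 50 (1983).

[Di] C. Diem, An index calculus algorithm for plane curves of small degree, ANTS VII, Springer (2006).

[En] A. Entin, Monodromy of hyperplane sections of curves and decomposition statistics over finite fields, Int. Math. Res. Not. (2021).

[FRS] J. Fasel, R. A. Rao, R. G. Swan, On stably free modules over affine algebras, Publ. Math. IHÉS 116 (2012).

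[Gab] O. Gabber, K-theory of Henselian local rings and Henselian pairs, Contemp. Math. 126 (1992).

[Gar] H. Garland, $p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups, Ann. of Math. 97 (1973).

[Ge] T. Geisser, Duality via cycle complexes, Ann. of Math. 172 (2010).

[GH] T. Geisser, L. Hesselholt, On the relative and bi-relative algebraic K-theory of rings of finite characteristic, J. Amer. Math. Soc. 24 (2011).

[GL] T. Geisser, M. Levine, The K-theory of fields in characteristic $p$, Invent. Math. 139 (2000).

[Gr] O. Gregory, Motivic cohomology and algebraic K-theory of some surfaces over finite fields, arXiv:2302.09867.

[Il] L. Illusie, Complexe de de Rham–Witt et cohomologie cristalline, Ann. Sci. École Norm. Sup. 12 (1979).

[KST] M. Kerz, F. Strunk, G. Tamme, Algebraic K-theory and descent for blow-ups, Invent. Math. 211 (2018).

[Li] H. Lindel, On the Bass–Quillen conjecture concerning projective modules over polynomial rings, Invent. Math. 65 (1981).

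[MK] N. Mohan Kumar, Stably free modules, Amer. J. Math. 107 (1985).

[Mo] F. Morel, $\mathbb A^1$-algebraic topology over a field, Lecture Notes in Math. 2052, Springer (2012).

[MVW] C. Mazza, V. Voevodsky, C. Weibel, Lecture notes on motivic cohomology, Amer. Math. Soc. (2006).

[Ra] R. A. Rao, An elementary transformation of a special unimodular vector to its top coefficient vector, Proc. Amer. Math. Soc. 93 (1985).

[RK] R. A. Rao, W. van der Kallen, Improved stability for $SK_1$ and $WMS_d$ of a non-singular affine algebra, Astérisque 226 (1994).

[Sh] S. Sharma, Unimodular rows over affine algebras over algebraic closure of a finite field, arXiv:2210.05554.

[Su1] A. A. Suslin, Reciprocity laws and the stable rank of polynomial rings, Math. USSR-Izv. 15 (1980).

[Su2] A. A. Suslin, Higher Chow groups and étale cohomology, Ann. of Math. Stud. 143 (2000).

[Sy] T. Syed, A generalized Vaserstein symbol, Ann. K-Theory 4 (2019).

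[Va1] L. N. Vaserstein, On the stabilization of the general linear group over a ring, Math. USSR-Sb. 8 (1969).

[Va2] L. N. Vaserstein, Stable rank of rings and dimensionality of topological spaces, Funct. Anal. Appl. 5 (1971).

[Vo] T. Vorst, The general linear group of polynomial rings over regular rings, Comm. Algebra 9 (1981).

[VS] L. N. Vaserstein, A. A. Suslin, Serre's problem on projective modules over polynomial rings, and algebraic K-theory, Math. USSR-Izv. 10 (1976).
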